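\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\les}{\lessapprox}
\newcommand{\ges}{\gtrapprox}
\newcommand{\rsum}{\sideset{}{'}\sum}
\numberwithin{equation}{section}

\begin{document}
\title{Density theorems for Dirichlet and automorphic $L$-functions
in the half-plane $\sigma>3/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf 1.} A density theorem bounds the number of zeros of a family of
$L$-functions to the right of the critical line. Since the work of Hal\'asz
and Tur\'an \cite{HT} it has been known that for $\sigma>3/4$ such bounds are
governed by the $L$-functions attached to pairs of members of the family.
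Pintz \cite{Pin1} made this dependence explicit for arbitrary sets of
Dirichlet characters, estimating each $L(s,\chi\overline{\chi'})$ by a bound of
Burgess type.

We show that one can do better without estimating these functions. Their mean
square can be made to appear on both sides of Hal\'asz's inequality, where it
cancels. This sharpens Pintz's theorem and gives the density hypothesis for
$\sigma>3/4$. As no subconvexity bound is needed, it also extends the theorem
to automorphic $L$-functions of every degree.

Recent events make this extension important. The preprint \cite{OAI} gives the
zero-free half-plane $\sigma>7/8$ for Dirichlet $L$-functions. Proofs of the
Riemann hypothesis (see \cite{Pin2}) and of its analogue for Dirichlet
$L$-functions (by Alp\"oge, as reported in arXiv:2612.27845) have since been
announced. We know the last two only from these reports, and we use none of
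the three. If they are correct, no zeros remain to be counted in degree one.
For general cusp forms of higher degree, to our knowledge, no zero-free
half-plane $\sigma>1-c$ has been claimed.

\setcounter{section}{2}\setcounter{equation}{0}
\medskip
{\bf 2.} Let $\cA_m$ be the set of cuspidal automorphic representations of
$GL_m$ over $\mathbb Q$ whose central character is unitary and trivial on the
positive reals. Thus $\cA_1$ is the set of primitive Dirichlet characters.
Let $N(\alpha,T,\pi)$ count, with multiplicity, the zeros
$\varrho=\beta+i\gamma$ of $L(s,\pi)$ with $\beta\ge\alpha$, $|\gamma|\le T$.
Its sum over the characters mod $q$ is denoted by $N(\alpha,T,q)$, and its sum
over the primitive characters of conductor at most $Q$ by $N^*(\alpha,T,Q)$.
We write $C(\pi)$ and $C(\pi\times\tilde\pi')$ for the analytic conductors,
defined after \eqref{fe}. For $m=1$ they are the conductors of $\chi$ and
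$\chi\overline{\chi'}$, up to bounded factors.

Let $\cH$ be a set of primitive characters with
\beq\label{fam}
\operatorname{cond}\chi\le M,\qquad
\operatorname{cond}\chi\overline{\chi'}\le K\qquad(\chi,\chi'\in\cH).
\eeq
For $\alpha>4/5$, Theorem 1 of \cite{Pin1} bounds the total number $J$ of their
zeros in the above region by
\beq\label{pintz}
J\ll_\ve\Bigl(M^{\frac1{2\alpha-1}}K^{\frac1{(2\alpha-1)(4\alpha-3)}}
T^{\frac2{4\alpha-3}}\Bigr)^{(\frac34+\ve)(1-\alpha)} .
\eeq
Our main result is the following. It does not assume the Ramanujan conjecture.

\begin{theorem}\label{t1}
Let $\cH\subset\cA_m$ be finite, with $C(\pi)\le M$ and
$C(\pi\times\tilde\pi')\le K$ for all $\pi,\pi'\in\cH$. Put
$J=\sum_{\pi\in\cH}N(\alpha,T,\pi)$. Then for $3/4+\ve\le\alpha\le1-\ve$ and
$T\ge3$,
\beq\label{main1}
J\ll_{m,\ve}\Bigl(MT^m\,\bigl(KT^{m^2}\bigr)^{\frac2{1+\sqrt{4\alpha-3}}}
\Bigr)^{(1+\ve)(1-\alpha)} .
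\eeq
If $m=1$, the factor $MT$ may be replaced by $(MT)^{2/(6\alpha-3)}$.
\end{theorem}

Since $C(\pi\times\tilde\pi')\ll_m(C(\pi)C(\pi'))^m$ (see
\cite[Ch.~5]{IK}), we deduce

\begin{corollary}\label{c1}
With $u=(1+\sqrt{4\alpha-3})/2$ we have, in the same range,
\[
\sum_{\pi\in\cA_m,\ C(\pi)\le Q}N(\alpha,T,\pi)\ll_{m,\ve}
\bigl(Q^{1+2m/u}\,T^{m+m^2/u}\bigr)^{(1+\ve)(1-\alpha)} .
\]
\end{corollary}

For $m=1$, Theorem~\ref{t1} lowers all three exponents of \eqref{pintz}
throughout $4/5<\alpha\le7/8$, the range not covered by \cite{OAI}. At
$\alpha=5/6$, for example, $M^{9/8}K^{27/8}T^{9/2}$ is replaced by
$MK^{1.268}T^{2.268}$.

For $m\ge2$, general families were studied by Kowalski and Michel \cite{KM},
Brumley, Thorner and Zaman \cite{BTZ}, Humphries and Thorner \cite{HuT}, and
Pascadi and Thorner \cite{PT}. These works bound each Rankin--Selberg function
separately. With the convexity bound, Hal\'asz's inequality requires
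polynomials of length $K^{1/(4\alpha-2)}$, and so gives at best the exponent
$1/(2\alpha-1)$ for $K$. The exponent in \eqref{main1} is smaller for every
$3/4<\alpha<1$. At $\alpha=4/5$ it is $1.381\ldots$ in place of $5/3$.

For characters, and for twists of a fixed form, the product in \eqref{main1}
can be exchanged for a sum.

\begin{theorem}\label{t2}
Fix $\pi_0\in\cA_m$ and an integer $k\ge1$. Let $\cH$ satisfy \eqref{fam}, and
put $J=\sum_{\chi\in\cH}N(\alpha,T,\pi_0\otimes\chi)$ and
\[
c_k=\max\Bigl(\frac{k+1}{(k-1)\alpha+1},\ \frac1{2\alpha-1}\Bigr).
\]
Then for $3/4+\ve\le\alpha\le1-\ve$ and $T\ge3$,
\beq\label{main2}
J\ll_{\pi_0,k,\ve}\bigl((KT)^{c_k}+(MT)^{km}\bigr)^{(1+\ve)(1-\alpha)} .
\eeq
If $m=1$, then $MT$ may again be replaced by $(MT)^{2/(6\alpha-3)}$.
\end{theorem}

As $c_1=2$, this contains the density hypothesis for $\alpha>3/4$.

\begin{corollary}\label{c2}
For $3/4+\ve\le\alpha\le1$ and $T\ge3$,
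\beq\label{dh}
N(\alpha,T,q)\ll_\ve(qT)^{(2+\ve)(1-\alpha)},\qquad
N^*(\alpha,T,Q)\ll_\ve(Q^2T)^{(2+\ve)(1-\alpha)} .
\eeq
If also $\alpha\le1-\ve$, then
\begin{align}
\sum_{\chi\ (\mathrm{mod}\ q)}N(\alpha,T,\pi_0\otimes\chi)
&\ll_{\pi_0,\ve}(qT)^{(2+\ve)(1-\alpha)}\qquad(\pi_0\in\cA_2),\label{gl2}\\
N^*(\alpha,T,Q)&\ll_\ve(QT)^{(2c_3+\ve)(1-\alpha)},\label{bigQ}\\
N(\alpha,T,1)&\ll_\ve T^{(\frac4{4\alpha-1}+\ve)(1-\alpha)}
\qquad(\alpha\le7/8).\label{zeta}
\end{align}
\end{corollary}

Jutila \cite{Jut1} proved \eqref{dh} for $4/5\le\alpha\le1$. Apart from the
announcements above, the widest ranges known to us were $\alpha\ge15/19$ and
$\alpha\ge11/14$ for its two estimates (Heath-Brown \cite{Hea2,Hea3}) and
$\alpha\ge25/32$ for $\zeta(s)$ (Bourgain \cite{Bou}). The method of Guth and
Maynard \cite{GM,CGL} gives exponents larger than $2$ near $\alpha=3/4$.
For $q=1$ and holomorphic forms of level one, \eqref{gl2} was known for
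$\alpha\ge1407/1601$ \cite{CDV}. Pintz \cite{Pin2} recently reached
$\alpha>3/4$ in the $T$ aspect, assuming the Lindel\"of hypothesis for
$\zeta(s)$ and the Ramanujan bound.

The Riemann hypothesis for Dirichlet $L$-functions would imply a stronger form
of Theorem~\ref{t2}, by the argument of \cite{HT}. It does not supersede
Theorem~\ref{t1} for $m\ge2$, where that argument needs the Lindel\"of
hypothesis for Rankin--Selberg functions. Our results fall short in two
respects. We do not obtain the density hypothesis for $\alpha\le3/4$. Also,
unlike \eqref{pintz} and \eqref{dh}, the two theorems are not uniform as
$\alpha\to1$.

The reflection method used below is due to Huxley \cite{Hux}. The majorant
principle and the use of auxiliary primes come from the work of Jutila
\cite{Jut2} and Heath-Brown \cite{Hea4} on double zeta sums; \cite{Hea4} also
bounds such a sum recursively by reflection. The positivity of
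Rankin--Selberg matrices is taken from Lichtman and Pascadi \cite{LP} and from
\cite{PT}. What we add is Lemma~\ref{hal}, together with a choice of weight in
it for which the unknown mean square cancels.

\setcounter{section}{3}\setcounter{equation}{0}
\medskip
{\bf 3.} We begin with the known facts that we need. Let $F(s)$ be $L(s,\pi)$
or $L(s,\pi\times\tilde\pi')$, where $\pi,\pi'\in\cA_m$. In the first case put
$m_F=m$, $\vartheta=\frac12-\frac1{m^2+1}$, and in the second $m_F=m^2$,
$\vartheta=1-\frac2{m^2+1}$. Then $F$ has an Euler product of degree $m_F$,
absolutely convergent for $\sigma>1$, whose local roots have modulus at most
$p^\vartheta$. It is entire, except for a simple pole at $s=1$ when $F=\zeta$
or $F=L(s,\pi\times\tilde\pi)$. It satisfies
\beq\label{fe}
F(s)=\Theta(s)\overline{F(1-\bar s)},\qquad
\Theta(s)=\omega_Fq_F^{1/2-s}\prod_{j\le m_F}
\frac{\Gamma_{\mathbb R}(1-s+\bar\kappa_j)}{\Gamma_{\mathbb R}(s+\kappa_j)},
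\eeq
with $|\omega_F|=1$ and $\operatorname{Re}\kappa_j\ge-\vartheta$. Its analytic
conductor is $C=q_F\prod(3+|\kappa_j|)$. In fixed strips, away from the pole,
$F(s)\ll(C(1+|t|))^{O(1)}$. There are $O(\log(C(2+|t|)))$ non-trivial zeros with
$|\gamma-t|\le1$. For all this see \cite[Ch.~5]{IK} and \cite{ST}. By Stirling's
formula, for bounded $\sigma\le1/2$,
\beq\label{stir}
\Theta(s)\ll\bigl(C(1+|t|)^{m_F}\bigr)^{1/2-\sigma}
\quad\text{if}\quad|1-\sigma+\operatorname{Re}\kappa_j|\gg1\text{ for all }j .
\eeq
This condition always holds for $F=L(s,\pi)$.

Let $\lambda_\pi$, $\mu_\pi$ and $\lambda_{\pi\times\tilde\pi'}$ be the
coefficients of $L(s,\pi)$, $1/L(s,\pi)$ and $L(s,\pi\times\tilde\pi')$.
The bounds of Li \cite{Li} (see also \cite{HuT}) give, for every $\delta>0$,
\beq\label{li}
\operatorname*{Res}_{s=1}L(s,\pi\times\tilde\pi)\ll_{m,\delta}C(\pi)^\delta,
\qquad
\sum_{n\le x}\lambda_{\pi\times\tilde\pi}(n)\ll_{m,\delta}
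C(\pi)^\delta x^{1+\delta}.
\eeq

We also need the local factors (\cite{JPSS}; see Brumley's appendix to
\cite{ST}). The component $\pi_p$ determines a list of triples
$(\tau_i,n_i,z_i)$. Here $\tau_i$ is a class of supercuspidal representations
modulo unramified twists, $n_i\ge1$ is an integer and $z_i\in\mathbb C$.
If $e(\tau)$ is the number of unramified self-twists of $\tau$, then
\begin{gather*}
L_p(s,\pi)=\prod_{\tau_i=1}(1-z_ip^{-s})^{-1},\\
L_p(s,\pi\times\tilde\pi')=\prod_{\tau_i=\tau'_j}\
\prod_{0\le\nu<\min(n_i,n'_j)}
\bigl(1-(z_i\overline{z'_j}\,p^{\nu-s})^{e(\tau_i)}\bigr)^{-1}.
\end{gather*}
With $x_{\tau,\nu,h}(\pi)=\sum_{\tau_i=\tau,\,n_i>\nu}z_i^{he(\tau)}$ it
follows, as in \cite[\S4]{LP}, that
\beq\label{loc}
\log L_p(s,\pi\times\tilde\pi')=\sum_\tau\sum_{\nu\ge0}\sum_{h\ge1}
\frac{p^{he(\tau)(\nu-s)}}h\,x_{\tau,\nu,h}(\pi)\overline{x_{\tau,\nu,h}(\pi')},
\eeq
while $\log L_p(s,\pi)=\sum_hx_{1,0,h}(\pi)p^{-hs}/h$.

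\smallskip
Put $Z=KMT$ and $\cL=\log Z$. By increasing $T$ we may assume that $Z$ is
large. Fix $\alpha\in(3/4,1)$ and a small $\eta>0$. We shall prove
\eqref{main1} and \eqref{main2} with outer exponent $1-\alpha$ and an extra
factor $Z^{O_k(\eta)}$. This suffices, since $J$ is monotonic in $\alpha$ and
the exponents are continuous, so that a finite set of values of $\alpha$ covers
$[3/4+\ve,1-\ve]$.

Let $\delta>0$ be sufficiently small in terms of $m,k,\alpha,\eta$ and $\pi_0$,
and put
\[
X=Z^\eta,\qquad \Delta=Z^\delta .
\]
Implied constants may depend on all these fixed parameters. We write $A\les B$
if $A\ll Z^{c\delta}B$ with $c$ independent of $\delta$. Exponents written as
$Z^{O(1)}$ are also independent of $\delta$. Thus any fixed negative power of
$X$ outweighs the loss in $\les$. An integer is called \emph{rough} if all its
prime factors exceed $2^{1/\delta}$, and $\sum'$ denotes a sum over rough
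integers.

A \emph{system} is a list of pairs $(\pi_r,t_r)$, $1\le r\le R$, with
$\pi_r\in\cH$, $|t_r|\le T+\Delta$, and $|t_r-t_{r'}|\ge1$ whenever $r\ne r'$
and $\pi_r=\pi_{r'}$. Define $R\times R$ matrices $\Psi(n)$ by
\[
F_{rr'}(s)=L(s+it_r-it_{r'},\pi_r\times\tilde\pi_{r'})
=\sum_n\Psi(n)_{rr'}\,n^{-s}.
\]
Let $\lambda(n)$ and $\mu(n)$ be the column vectors with entries
$\lambda_{\pi_r}(n)n^{-it_r}$ and $\mu_{\pi_r}(n)n^{-it_r}$.

We write $A\circ B$ for the entrywise product, and $A\preceq B$ if $B-A$ is
positive semidefinite. Put
$\langle A,B\rangle=\sum A_{rr'}\overline{B_{rr'}}$ and
$\|A\|^2=\langle A,A\rangle$. If $A,B\succeq0$, then $\langle A,B\rangle\ge0$,
and $A\circ B\succeq0$ by Schur's theorem. Hence inequalities between positive
semidefinite matrices may be multiplied entrywise. For vectors $v_n$, Cauchy's
inequality gives
\beq\label{cau}
\Bigl(\sum x_nv_n\Bigr)\Bigl(\sum x_nv_n\Bigr)^*\preceq
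\sum|x_n|^2\cdot\sum v_nv_n^* .
\eeq

\begin{lemma}\label{pos}
For all $n$ we have $\lambda(n)\lambda(n)^*\preceq\Psi(n)$ and
$\mu(n)\mu(n)^*\preceq\Psi(n)$. If $n$ is rough and $\ell$ is arbitrary, then
\beq\label{mult}
\Psi(n)\circ\Psi(\ell)\preceq(n\ell)^\delta\,\Psi(n\ell).
\eeq
\end{lemma}

\begin{proof}
By multiplicativity it is enough to consider powers of one prime $p$. Write
\[
\exp\Bigl(\sum_{h\ge1}y_hx^h/h\Bigr)=\sum_{h\ge0}Q_h(y_1,\dots,y_h)x^h .
\]
The polynomial $Q_h$ has degree at most $h$, and its coefficients are
non-negative with sum $1$. Evaluating it entrywise, we have
\[
\Psi(p^h)=Q_h(P_1,\dots),\quad \lambda(p^h)=Q_h(a_1,\dots),\quad
\mu(p^h)=Q_h(-a_1,\dots),
\]
where, by \eqref{loc}, the matrices $P_h$ and vectors $a_h$ satisfy
$P_h\succeq a_ha_h^*$. Each monomial in the $P_h$ therefore dominates $vv^*$,
where $v$ is the same monomial in the $a_h$. Now \eqref{cau} gives the first
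two assertions.

Squaring the generating series gives
\[
\sum_{i=0}^h\Psi(p^i)\circ\Psi(p^{h-i})=Q_h(2P_1,\dots,2P_h)
\preceq2^h\Psi(p^h).
\]
All terms on the left are positive semidefinite, and $2^h\le p^{h\delta}$ if
$p\mid n$. The primes not dividing $n$ contribute equally to
$\Psi(n)\circ\Psi(\ell)$ and $\Psi(n\ell)$. This proves \eqref{mult}.
\end{proof}

In particular $\langle\Psi(n),\Psi(\ell)\rangle\ge0$. Expanding the square, we
obtain the majorant principle
\beq\label{maj}
\Bigl\|\sum x_n\Psi(n)\Bigr\|\le\Bigl\|\sum y_n\Psi(n)\Bigr\|
\qquad\text{if }|x_n|\le y_n .
\eeq
Note that $\|\Psi(1)\|=R$. The lemma for a single representation, together with
\eqref{li}, shows that $\sum_{n\le x}(|\lambda_\pi(n)|^2+|\mu_\pi(n)|^2)\les x$
when $x,C(\pi)\le Z^{O(1)}$.

The next two lemmas follow standard lines.

\begin{lemma}\label{refl}
Let $C(\pi)(1+|t|)^m\ll H\le Z^{O(1)}$, $Y\ge1$ and $V\ge\Delta H/Y$. Let $g$ be
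holomorphic for $\sigma\le1/2$, with $g(\sigma+iv)\ll_BY^\sigma(1+|v|)^{-B}$ in
$-B\le\sigma\le1/2$ for every $B>0$. Then, for every $B\ge2$,
\[
\int_{(1/2)}L(s+it,\pi)g(s)\,ds\ll_B
Y^{1/2}\int_{-\infty}^\infty
\Bigl|\sum_{n\le V}\frac{\lambda_\pi(n)}{n^{1/2+it+iv}}\Bigr|
\frac{dv}{(1+|v|)^B}+Z^{-B}.
\]
\end{lemma}

\begin{proof}
Subtract $\Theta(s+it)\sum_{n\le V}\overline{\lambda_\pi(n)}n^{s+it-1}$ from
$L(s+it,\pi)$. Since $|\Theta|=1$ on the critical line, the subtracted part
gives the first term. The difference is holomorphic for $\sigma\le1/2$, and we
move its integral to $\sigma=-h$, where $h\ge1$. There
$\sum_{n>V}|\lambda_\pi(n)|n^{-1-h}\ll V^{1-h}$. By \eqref{fe} and \eqref{stir}
the integral is
\[
\ll_hH^{1/2+h}Y^{-h}V^{1-h}\le H^{3/2}\Delta^{1-h},
\]
and we take $h$ large.
\end{proof}

\begin{lemma}\label{det}
Put $D=MT^m$ in the case of Theorem~\ref{t1}, and $D=(MT)^m$ in the case of
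Theorem~\ref{t2}. Unless $J\les1$, there are a system with $R\ges J$, a number
$N$ with $X\le N\le2D^{1/2}X^{10}$, and a vector $d\in\mathbb C^R$ such that
\beq\label{large}
|d_r|\ges N^\alpha\quad(1\le r\le R),\qquad
dd^*\preceq G\rsum_{N\le n<2N}\Psi(n),\qquad G\les N .
\eeq
If $m=1$, then $D^{1/2}$ may be replaced by $D^{1/(6\alpha-3)}$.
\end{lemma}

In the case of Theorem~\ref{t2} the system, and hence $\Psi$, is formed from the
characters in $\cH$.

\begin{proof}
Let $\varrho$ be one of our zeros, belonging to $L(s,\pi)$; in Theorem~\ref{t2},
$\pi=\pi_0\otimes\chi$. We discard the $O(\Delta\cL)$ zeros of $\zeta(s)$ with
$|\gamma|\le\Delta$. Put
\[
E(s)=\prod_{p\le2^{1/\delta}}L_p(s,\pi)^{-1}\rsum_{n\le X}\mu_\pi(n)n^{-s}.
\]
Then $E(s)\ll X^{3/2-\sigma}$ for bounded $\sigma\le1/2$, and
\[
L(s,\pi)E(s)=\rsum_nb_\pi(n)n^{-s},\qquad
b_\pi(n)=\sum_{\ell\mid n,\ \ell\le X}\mu_\pi(\ell)\lambda_\pi(n/\ell).
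\]
Let $w$ be smooth, with $0\le w\le1$, $w=1$ on $[0,1]$ and $w=0$ on
$[2,\infty)$. Its Mellin transform $\tilde w$ decays rapidly on vertical lines,
and its only pole is a simple one at $0$. Take $Y=D^{1/2}X^{10}$. Since
$L(\varrho,\pi)=0$, Mellin inversion gives
\beq\label{detect}
1+\rsum_{n>X}\frac{b_\pi(n)}{n^\varrho}w\Bigl(\frac nY\Bigr)
=\frac1{2\pi i}\int_{(1/2)}L(s+i\gamma,\pi)g(s)\,ds+o(1).
\eeq
Here the error comes from the possible pole of $\zeta$, and for bounded
$\sigma\le1/2$
\[
g(s)=E(s+i\gamma)\tilde w(s-\beta)Y^{s-\beta}
\ll_BX^{3/2}Y^{-\alpha}(Y/X)^\sigma(1+|\operatorname{Im}s|)^{-B}.
\]
We put $\varrho$ in class I if the sum in \eqref{detect} has modulus at least
$1/2$, and in class II otherwise.

In class I, some block $N\le n<2N$ with $N=2^iX\le2Y$ contributes
$\gg1/\cL$. Expand
$n^{-\beta}=N^{-\beta}\sum_h(-\beta)^h\log^h(n/N)/h!$. The terms with $h>\cL$
are negligible. So for some $h\le\cL$, with $t=\gamma$, $f_\pi=b_\pi$ and
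$\omega(n)=w(n/Y)\log^h(n/N)$, we have $|\omega(n)|\le1$ and
\beq\label{poly}
\Bigl|\rsum_{N\le n<2N}\omega(n)f_\pi(n)n^{-it}\Bigr|\gg N^\alpha/\cL .
\eeq

In class II the integral in \eqref{detect} is $\gg1$. Apply Lemma~\ref{refl}
with $D$ and $Y/X$ in place of $H$ and $Y$, and with $V=D^{1/2}$. The range
$|v|>\Delta$ is negligible, so for some $t$ with $|t-\gamma|\le\Delta$,
\[
\Bigl|\sum_{n\le V}\lambda_\pi(n)n^{-1/2-it}\Bigr|
\gg Y^{\alpha-1/2}X^{-1}\ge V^{\alpha-1/2}X^{3/2}.
\]
Factor out from $n$ its part $n_1$ composed of primes $p\le2^{1/\delta}$. There
are $\les1$ possible $n_1$, and $\sum|\lambda_\pi(n_1)|n_1^{-1/2}\ll1$. Hence,
for some $n_1$ and some $N=2^i\le V$, the left side of \eqref{poly} is at least
$N^\alpha X$, where now $f_\pi=\lambda_\pi$, and $\omega(n)=(N/n)^{1/2}$ for
$n\le V/n_1$, $\omega(n)=0$ otherwise. As this sum is $\les N$, we have
$N\ge X$.

If $m=1$, we may instead take $Y=D^{1/(6\alpha-3)}X^{10}$. Petrow and Young
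\cite{PY} proved $L(\frac12+it,\chi)\ll_\delta(q(1+|t|))^{1/6+\delta}$ for
primitive $\chi$ mod $q$. The integral in \eqref{detect} is then
$\les X^{-3/2}$, and class II is empty.

There are $\les1$ choices for the class, $N$ and $\omega$, and we keep the most
frequent one. For each member of $\cH$, a unit interval contains the points $t$
of $O(\Delta\cL)$ zeros. So we can select a system with $R\ges J$. Let $d_r$ be
the sum in \eqref{poly} for its $r$-th pair.

In the case of Theorem~\ref{t1}, let $f(n)$ be the vector with entries
$f_{\pi_r}(n)n^{-it_r}$. Lemma~\ref{pos} and \eqref{cau} give
$f(n)f(n)^*\preceq\tau(n)^2n^\delta\Psi(n)$ for rough $n$, where $\tau(n)$ is the
number of divisors. A second use of \eqref{cau} gives \eqref{large}.

In the case of Theorem~\ref{t2}, rough integers are coprime to the conductor of
$\pi_0$, so that $f_{\pi_0\otimes\chi}(n)=f_{\pi_0}(n)\chi(n)$. The preceding
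inequality for $\pi_0$ alone gives $\sum'_{n<2N}|f_{\pi_0}(n)|^2\les N$. Now
\eqref{large} follows from Lemma~\ref{pos} and from \eqref{cau} with
$x_n=\omega(n)f_{\pi_0}(n)$.
\end{proof}

From now on we work with the system of Lemma~\ref{det}. Define the matrices
\[
A(V)=\sum_{V\le\ell<4V}\Psi(\ell),\qquad
B(Y)_{rr'}=\int_{(1/2)}F_{rr'}(s)e^{s^2/4}Y^s\,ds .
\]
The next lemma is Hal\'asz's inequality with $A(V)$ as a weight.

\begin{lemma}\label{hal}
Let $j\ge0$ be an integer bounded independently of $Z$ and $\delta$, and let
$1\le V\le Z^{O(1)}$. Then
\beq\label{key}
\|A(V)\|^2\les RN^{2j(1-\alpha)}V^2+N^{-2j(2\alpha-1)}\|B(N^jV)\|^2 .
\eeq
\end{lemma}

\begin{proof}
Write $A=A(V)$, $Y=N^jV$ and
$\Omega=\sum_n\exp(-\log^2(n/Y))\Psi(n)$. Multiply $A$ entrywise by $j$ copies of
the matrix inequality in \eqref{large}, and apply \eqref{mult} $j$ times. The
products $n_1\cdots n_j\ell$ that occur lie in $[Y,2^{j+2}Y]$, and each integer
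arises $\les1$ times. Hence
\[
\bigl((d_r\overline{d_{r'}})^jA_{rr'}\bigr)_{r,r'}\preceq G'\,\Omega,
\qquad G'\les N^j .
\]
Take the inner product of both sides with the positive semidefinite matrix whose
entries are $(d_r\overline{d_{r'}}/|d_rd_{r'}|)^jA_{rr'}$. The left side becomes
$\sum|d_rd_{r'}|^j|A_{rr'}|^2$, and so
\[
N^{j(2\alpha-1)}\|A\|^2\les\sum_{r,r'}|\Omega_{rr'}||A_{rr'}| .
\]
The Mellin transform of $\exp(-\log^2y)$ is a constant multiple of $e^{s^2/4}$.
Thus $\Omega_{rr'}$ is a constant multiple of $B(Y)_{rr'}$, plus a residue if
$\pi_r=\pi_{r'}$. In that case \eqref{li} shows that the residue is
$\les Ye^{-|t_r-t_{r'}|}$ and that $|A_{rr'}|\les V$. The spacing of the $t_r$ and
Cauchy's inequality now give
\[
N^{j(2\alpha-1)}\|A\|^2\les RYV+\|A\|\,\|B(Y)\| ,
\]
which implies \eqref{key}.
\end{proof}

We now prove Theorem~\ref{t1}. Put
\beq\label{par}
u=\frac{1+\sqrt{4\alpha-3}}2,\qquad H=K(T+\Delta)^{m^2},\qquad U=H^{1/2}X .
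\eeq
Then $1/2<u<1$ and $u(1-u)=1-\alpha$. Let $\Phi$ be the maximum of
$V^{-u}\|A(V)\|$ over $V=1,2,4,\dots$ with $V\le U\cL^2$. By \eqref{maj},
$\Phi\ge\|\Psi(1)\|=R$. We shall not need an upper bound for $\Phi$.

\begin{lemma}\label{dual}
If $R\ge U^{2(1-u)}$ and $Y\ge1$, then $\|B(Y)\|\les Y^{1-u}H^{u-1/2}\Phi$.
\end{lemma}

\begin{proof}
Fix $r,r'$ and write $F=F_{rr'}$. Among the numbers $u+h\delta$,
$h=0,1,\dots,m^2$, there is one, say $u'$, with
$|u'+\operatorname{Re}\kappa_j|\ge\delta/2$ for all $m^2$ parameters $\kappa_j$.
As $\delta$ is small, $u'\le(1+u)/2$. Put
\[
I=\int_{-\infty}^\infty|F(u'+iv)|e^{-|v|}dv,\qquad
I'=\int_{-\infty}^\infty|F(1-u'+iv)|e^{-|v|}dv .
\]
Move the integral defining $B(Y)_{rr'}$ to $\sigma=1-u'$. In $I'$ use \eqref{fe}
and \eqref{stir} for $|v|\le\cL^2$, and polynomial growth elsewhere. This gives
\beq\label{II}
B(Y)_{rr'}\ll Y^{1-u}I',\qquad I'\ll\cL^{m^2}H^{u'-1/2}I+1 .
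\eeq
Next, in the identity
\[
\sum_n\Psi(n)_{rr'}\,n^{-u'-iv}e^{-n/U}
=\frac1{2\pi i}\int_{(1)}F(u'+iv+s)\Gamma(s)U^s\,ds
\]
move the line to $\sigma=1-2u'$. We cross $s=0$, with residue $F(u'+iv)$, and
also the pole of $F$ if $\pi_r=\pi_{r'}$. Take absolute values and integrate
against $e^{-|v|}$, using $\Gamma(s)\ll e^{-3|\operatorname{Im}s|/2}$. We obtain
\[
I\ll I_{rr'}+\rho_{rr'}+U^{1-2u'}I',
\]
where
\[
I_{rr'}=\int_{-\infty}^\infty
\Bigl|\sum_n\Psi(n)_{rr'}\,n^{-u'-iv}e^{-n/U}\Bigr|e^{-|v|}dv ,
\]
and $\rho_{rr'}\les U^{1-u}e^{-|t_r-t_{r'}|}$ if $\pi_r=\pi_{r'}$, while
$\rho_{rr'}=0$ otherwise. Since $U^{1-2u'}H^{u'-1/2}\le X^{1-2u}$, the term
$U^{1-2u'}I'$ is $o(I)+O(1)$ by \eqref{II}. Hence $I\ll I_{rr'}+\rho_{rr'}+1$, and
\[
|B(Y)_{rr'}|\les Y^{1-u}H^{u-1/2}(I_{rr'}+\rho_{rr'}+1).
\]
Square and sum over $r,r'$. We have
$\sum(\rho_{rr'}^2+1)\les RU^{2(1-u)}+R^2\ll\Phi^2$. For $I_{rr'}$ apply Cauchy's
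inequality, sum over the $m^2+1$ possible values of $u'$, and use \eqref{maj}:
\[
\sum_{r,r'}I_{rr'}^2\ll\Bigl\|\sum_n\Psi(n)n^{-u}e^{-n/U}\Bigr\|^2
\ll\cL^2\Phi^2 .
\]
In the last step each dyadic block with $n\le U\cL^2$ has norm at most $\Phi$,
and the remaining terms have norm $O(R)$.
\end{proof}

We claim that
\beq\label{Rbound}
R\les U^{2(1-u)}N^{2(1-\alpha)} .
\eeq
We may assume $R\ge U^{2(1-u)}$. Choose $V$ attaining the maximum $\Phi$, and let
$j\ge0$ be the least integer with $N^{ju}V\ge U$. Since $N\ge X$ and
$V\le U\cL^2$, the integer $j$ is bounded and
\beq\label{jchoice}
U\le N^{ju}V\le N^uU .
\eeq
Insert Lemma~\ref{dual} into \eqref{key} and divide by $V^{2u}$. Using
$1-\alpha=u(1-u)$, we get
\[
\Phi^2\les R\,(N^{ju}V)^{2(1-u)}
+\Bigl(\frac H{(N^{ju}V)^2}\Bigr)^{2u-1}\Phi^2 .
\]
By \eqref{jchoice} the coefficient of $\Phi^2$ on the right is at most
$X^{2-4u}$, so that term can be absorbed into the left side. As $\Phi\ge R$,
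\eqref{Rbound} follows.

By Lemma~\ref{det} we conclude that $J\les X^6H^{1-u}D^{1-\alpha}$, where $D$ may
be replaced by $D^{2/(6\alpha-3)}$ if $m=1$. Since $1-u=(1-\alpha)/u$, this
proves Theorem~\ref{t1}.

\setcounter{section}{4}\setcounter{equation}{0}
\subsubsection*{Proof of Theorem~\ref{t2} and Corollary~\ref{c2}}

{\bf 4.} The system now consists of pairs $(\chi_r,t_r)$, and
\[
\Psi(n)_{rr'}=\chi_{rr'}(n)\,n^{-i(t_r-t_{r'})},
\]
where $\chi_{rr'}$ is the primitive character inducing
$\chi_r\overline{\chi_{r'}}$. Thus $\Psi(n\ell)=\Psi(n)\circ\Psi(\ell)$ for all
$n,\ell$. For given $r,r'$ we have $|\Psi(p)_{rr'}|=1$ for all but $O(\cL)$
primes $p$. This will allow us to choose the length of the weight freely. Put
\[
H=K(T+\Delta),\qquad P=N^{2(1-\alpha)},\qquad W=N^{4\alpha-3},
\]
so that $N=P^2W$, and let
\[
S(V)=\Bigl\|\sum_{\ell\le V}\ell^{-1/2}\Psi(\ell)\Bigr\|^2 .
\]
By \eqref{maj}, $S$ is non-decreasing. Also $S(1)=R^2$, and $S(V)=0$ for $V<1$.

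\begin{lemma}\label{rec}
For $j\ge1$ bounded as in Lemma~\ref{hal}, and $0<V\le H$,
\beq\label{recur}
S(V)\les RP^jV+W^{-j}S\Bigl(\frac H{N^jV}\Bigr).
\eeq
\end{lemma}

\begin{proof}
We may assume $V\ge1$. By \eqref{maj} there is $V_1=2^i\le V$ such that
$A_1=\sum_{V_1\le\ell<2V_1}\Psi(\ell)$ satisfies $S(V)\ll\cL^2\|A_1\|^2/V_1$.
Put $V_0=\Delta V$, and let $p$ run over the primes in $[V_0/V_1,2V_0/V_1)$.
An integer has $O(\cL)$ representations as $p\ell$. Using \eqref{maj}, and then
dropping the non-negative cross terms, we find
\[
\cL^2\|A(V_0)\|^2\gg\Bigl\|\sum_p\Psi(p)\circ A_1\Bigr\|^2
\ge\sum_p\|\Psi(p)\circ A_1\|^2\gg\frac{V_0}{V_1\cL}\|A_1\|^2 .
\]
The last step holds entry by entry, since $V_0/V_1\ge\Delta$. Hence
$V_0S(V)\les\|A(V_0)\|^2$.

Each $F_{rr'}$ is a shifted Dirichlet $L$-function, so Lemma~\ref{refl} applies
to $B(Y)_{rr'}$. With Cauchy's inequality and \eqref{maj} it gives
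\[
\|B(Y)\|^2\ll Y\,S(\Delta H/Y)+R^2 .
\]
Take $Y=N^jV_0$, insert both estimates into \eqref{key} for $V_0$, and divide by
$V_0$. We obtain \eqref{recur} with an additional term $N^{-j}R^2$. This is at
most $S(V)/X$ and can be absorbed.
\end{proof}

The map $V\mapsto H/(NV)$ is an involution. Applying Lemma~\ref{rec} twice with
$j=1$ gives, for $1\le V\le H$,
\[
S(V)\les RP\Bigl(V+\frac H{WNV}\Bigr)+W^{-2}S(V).
\]
Since $\alpha>3/4$, we have $W\ge X^{4\alpha-3}$ with a positive exponent, and the
last term can be absorbed. The two terms in the bracket are equal at
$V=H^{1/2}/(PW)$, and for smaller $V$ we use the monotonicity of $S$. Thus
\beq\label{Sbound}
S(V)\les R\bigl(PV+H^{1/2}W^{-1}\bigr)\qquad(0<V\le H).
\eeq
Insert this into the right side of \eqref{recur}. As $S(V)\ge R^2$ for
$1\le V\le H$, we get
\[
R\les P^jV+\frac{PH}{W^jN^jV}+\frac{H^{1/2}}{W^{j+1}} .
\]
The choice $V=\max\bigl(1,\,H^{1/2}W^{-j}P^{(1-3j)/2}\bigr)$ yields
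\beq\label{LV}
R\les N^{2j(1-\alpha)}+H^{1/2}N^{-e_j},
\eeq
where
\[
e_j=j(4\alpha-3)+\min\bigl((j-1)(1-\alpha),\,4\alpha-3\bigr)
=(j+1)\Bigl(\frac1{c_j}-2(1-\alpha)\Bigr).
\]

Let $j\ge k$ be the least integer with $N^{2(j+1)}>H^{c_k}$. It is bounded
because $N\ge X$, and $N^{2j}\le\max(H^{c_k},N^{2k})$. Since $c_j\le c_k$ and
$e_k>0$,
\[
N^{e_j}\ge\bigl(H^{c_k/2}\bigr)^{1/c_k-2(1-\alpha)}=H^{1/2-c_k(1-\alpha)} .
\]
Therefore
\beq\label{final}
R\les\bigl(H^{c_k}+N^{2k}\bigr)^{1-\alpha},
\eeq
and Theorem~\ref{t2} follows from Lemma~\ref{det}.

\smallskip
It remains to prove Corollary~\ref{c2}. A character and the primitive character
inducing it have the same zeros in $\sigma>0$. For $\alpha\le4/5$, \eqref{dh}
follows from Theorem~\ref{t2} with $k=1$, trivial $\pi_0$, and $(M,K)=(q,q)$ or
$(Q,Q^2)$. For $\alpha\ge4/5$ it is Jutila's theorem \cite{Jut1}. The choice
$k=1$, $m=2$, $M=K=q$ gives \eqref{gl2}. The choice $k=3$, $(M,K)=(Q,Q^2)$ gives
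\eqref{bigQ}, by the last assertion of Theorem~\ref{t2} and the inequality
$2/(2\alpha-1)\le2c_3$.

For \eqref{zeta}, take $Y=T^{1/(4\alpha-1)}X^{10}$ in the proof of
Lemma~\ref{det}. The zeros of class I have $N\le2Y$. They are covered by
\eqref{final} with $k=2$, because $c_2\le4/(4\alpha-1)$ for $3/4<\alpha\le7/8$.
A zero of class II satisfies
\[
\int_{\gamma-\Delta}^{\gamma+\Delta}|\zeta(\tfrac12+it)|\,dt
\gg Y^{\alpha-1/2}X^{-1}\ge T^{(\alpha-1/2)/(4\alpha-1)} .
\]
By H\"older's inequality and Heath-Brown's estimate
$\int_0^T|\zeta(\frac12+it)|^{12}dt\ll T^2\log^{17}T$ \cite{Hea1}, the number of
such zeros is
\[
\les T^{2-(12\alpha-6)/(4\alpha-1)}=T^{4(1-\alpha)/(4\alpha-1)} .
\]
This completes the proof.

\begin{thebibliography}{JPSS}\small
\bibitem[Bou]{Bou} J. Bourgain, On large values estimates for Dirichlet
polynomials and the density hypothesis for the Riemann zeta function,
\emph{Internat. Math. Res. Notices} (2000), no.~3.
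\bibitem[BTZ]{BTZ} F. Brumley, J. Thorner, A. Zaman, Zeros of Rankin--Selberg
$L$-functions at the edge of the critical strip, arXiv:1804.06402.
\bibitem[CDV]{CDV} B. Chen, G. Debruyne, J. Vindas, On the density hypothesis for
$L$-functions associated with holomorphic cusp forms, \emph{Rev. Mat. Iberoam.}
40 (2024).
\bibitem[CGL]{CGL} B. Chen, V. Gupta, Y. C. Li, Large value estimates for
Dirichlet polynomials with characters and zero density of Dirichlet
$L$-functions, arXiv:2507.08296.
\bibitem[GM]{GM} L. Guth, J. Maynard, New large value estimates for Dirichlet
polynomials, arXiv:2405.20552.
\bibitem[HT]{HT} G. Hal\'asz, P. Tur\'an, On the distribution of roots of Riemann
zeta and allied functions I, \emph{J. Number Theory} 1 (1969).
\bibitem[Hea1]{Hea1} D. R. Heath-Brown, The twelfth power moment of the
Riemann-function, \emph{Quart. J. Math. Oxford} (2) 29 (1978).
\bibitem[Hea2]{Hea2} D. R. Heath-Brown, Zero density estimates for the Riemann
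zeta-function and Dirichlet $L$-functions, \emph{J. London Math. Soc.} (2) 19
(1979).
\bibitem[Hea3]{Hea3} D. R. Heath-Brown, The density of zeros of Dirichlet's
$L$-functions, \emph{Canad. J. Math.} 31 (1979).
\bibitem[Hea4]{Hea4} D. R. Heath-Brown, A large values estimate for Dirichlet
polynomials, \emph{J. London Math. Soc.} (2) 20 (1979).
\bibitem[HuT]{HuT} P. Humphries, J. Thorner, Zeros of Rankin--Selberg
$L$-functions in families, arXiv:2103.05634.
\bibitem[Hux]{Hux} M. N. Huxley, Large values of Dirichlet polynomials I--III,
\emph{Acta Arith.} (1973--1975).
\bibitem[IK]{IK} H. Iwaniec, E. Kowalski, \emph{Analytic Number Theory},
Amer. Math. Soc., 2004.
\bibitem[JPSS]{JPSS} H. Jacquet, I. I. Piatetski-Shapiro, J. A. Shalika,
Rankin--Selberg convolutions, \emph{Amer. J. Math.} 105 (1983).
\bibitem[Jut1]{Jut1} M. Jutila, On Linnik's constant, \emph{Math. Scand.} 41
(1977).
\bibitem[Jut2]{Jut2} M. Jutila, Zero-density estimates for $L$-functions,
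\emph{Acta Arith.} 32 (1977).
\bibitem[KM]{KM} E. Kowalski, P. Michel, Zeros of families of automorphic
$L$-functions close to 1, \emph{Pacific J. Math.} 207 (2002).
\bibitem[Li]{Li} X. Li, Upper bounds on $L$-functions at the edge of the critical
strip, \emph{Internat. Math. Res. Notices} (2010), no.~4.
\bibitem[LP]{LP} J. D. Lichtman, A. Pascadi, Density theorems for $GL_n$ via
Rankin--Selberg $L$-functions, arXiv:2408.13682.
\bibitem[OAI]{OAI} OpenAI, The quasi-Riemann hypothesis: a zero-free half-plane
$\Re s>7/8$, preprint (2026), github.com/openai/math.
\bibitem[PT]{PT} A. Pascadi, J. Thorner, Large sieves for $GL_n$ and
applications, arXiv:2508.14888.
\bibitem[PY]{PY} I. Petrow, M. P. Young, The fourth moment of Dirichlet
$L$-functions along a coset and the Weyl bound, arXiv:1908.10346.
\bibitem[Pin1]{Pin1} J. Pintz, Some new density theorems for Dirichlet
$L$-functions, \emph{Banach Center Publ.} 118 (2019), 231--244.
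\bibitem[Pin2]{Pin2} J. Pintz, A consequence of the classical Lindel\"of
Hypothesis for the density of zeros of general Dirichlet series,
arXiv:2611.34587.
\bibitem[ST]{ST} K. Soundararajan, J. Thorner, Weak subconvexity without a
Ramanujan hypothesis (with an appendix by F. Brumley), \emph{Duke Math. J.} 168
(2019).
\end{thebibliography}
\end{document}
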